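\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\mm}{\mathsf{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Hersch-Payne-Schiffer inequalities in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Hersch's balancing argument from the first eigenvalue to all eigenvalues and obtain two higher dimensional versions of the Hersch-Payne-Schiffer inequality. First, on any bounded Lipschitz domain in $\R^n$, the $k$-th normalized Steklov eigenvalue and the $k$-th Neumann eigenvalue are at most the Weyl term of index $2k$. This gives P\'olya's Neumann conjecture up to a factor $2$ in the index, in place of Kr\"oger's factor $(n+2)/2$. Second, we find the sharp upper bound, with its equality cases, for every eigenvalue of the conformally covariant operator of order $n$ on $S^n$. For $n=1$ this bound is due to Hersch, Payne and Schiffer, and for $n=2$ to Karpukhin, Nadirashvili, Penskoi and Polterovich.
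\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded Lipschitz domain with outward normal $\nu$. Its Steklov eigenvalues
$$0=\sigma_0<\sigma_1\leq\sigma_2\leq\cdots$$
are the numbers $\sigma$, repeated according to multiplicity, for which a nonzero harmonic function satisfies $\p_\nu u=\sigma u$ on $\p\Omega$. We write $0=\mu_0<\mu_1\leq\cdots$ for the Neumann eigenvalues of $\Omega$. See \cite{CGGS} for a survey of the Steklov problem.

For simply connected plane domains, Hersch, Payne and Schiffer \cite{HPS} proved a family of product inequalities whose diagonal case is
\begin{equation}\label{eqn-HPS}
\sigma_k\,|\p\Omega|\leq 2\pi k .
\end{equation}
The constant is sharp for every $k$ \cite{GP}, and it is not attained when $k\geq2$ \cite{FS}. Since $\sigma_k|\p\Omega|\sim\pi k$, inequality \eqref{eqn-HPS} says that \emph{the $k$-th eigenvalue is at most the Weyl term of index $2k$}.

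Yang and Yu \cite{YY} carried the proof in \cite{HPS}, which uses conjugate harmonic functions, to higher dimensional manifolds, and Karpukhin \cite{K} extended their result to forms of all degrees. These inequalities bound a product of Steklov eigenvalues of differential forms by a Laplace eigenvalue of the boundary. For $n\geq3$ they do not bound a single eigenvalue by volumes alone, as \eqref{eqn-HPS} does. We prove two inequalities that do, and both keep the index $2k$.

The first concerns Euclidean domains. Let $B^n$ be the unit ball and let
$$W(j)=4\pi^2\left(\frac{j}{|B^n|\,|\Omega|}\right)^{2/n},$$
so that $\mu_k\sim W(k)$ by Weyl's law.

\begin{thm}\label{thm-domain}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded Lipschitz domain. Then, for every $k\geq1$,
\begin{equation}\label{eqn-domain}
\sigma_k\,\frac{|\p\Omega|}{|\Omega|}\leq W(2k)\qquad\mbox{and}\qquad \mu_k\leq W(2k).
\end{equation}
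More generally, let $V\in L^\infty(\Omega)$ and $b\in L^\infty(\p\Omega)$ be real valued. If the operator on $L^2(\Omega)$ defined by the form
$$\q(u)=\int_\Omega\big(|\nabla u|^2-Vu^2\big)-\int_{\p\Omega}bu^2,\qquad u\in H^1(\Omega),$$
has at most $k$ negative eigenvalues, then
\begin{equation}\label{eqn-potential}
\int_\Omega V+\int_{\p\Omega}b\leq|\Omega|\,W(2k).
\end{equation}
\end{thm}

Colbois, El Soufi and Girouard \cite{CEG} proved that $\sigma_k|\p\Omega|/|\Omega|\leq C_nW(k)$ for some dimensional constant $C_n$. Recent results on the lowest eigenvalues in this normalization can be found in \cite{V}. Homogenization \cite{GHL,GKL} and Weyl's law show that $C_n\geq1$. Theorem \ref{thm-domain} therefore places the best constant in the interval
$$1\leq C_n\leq 2^{2/n},$$
which shrinks to a point as $n\to\infty$. For $n=2$, Girouard, Karpukhin and Lagac\'e \cite{GKL} showed that the best constant is $2$.

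P\'olya's conjecture \cite{Po} asserts that $\mu_k\leq W(k)$. To our knowledge, the best constant previously known for all domains and all $k$ is the one in Kr\"oger's inequality \cite{Kr} of 1992,
$$\mu_k\leq W\Big(\frac{n+2}{2}\,k\Big).$$
Theorem \ref{thm-domain} improves it in every dimension $n\geq3$. It shows that the Neumann counting function is always at least one half of its Weyl term, whatever the dimension. We do not prove P\'olya's conjecture itself, and we do not claim that the factor $2$ in \eqref{eqn-domain} is optimal for $n\geq 3$.

Our second inequality is sharp for all $n$ and $k$. Let $P$ be the operator on the unit sphere $S^n$ which multiplies spherical harmonics of degree $l$ by
$$p_l=l(l+1)\cdots(l+n-1).$$
This is the conformally covariant operator of order $n$ \cite{Be,Br,GJMS}: the corresponding operator of a conformal metric with volume form $\rho\,dx$ is $\rho^{-1}P$. For a smooth positive function $\rho$, let $0=\lambda_0(\rho)<\lambda_1(\rho)\leq\cdots$ be the eigenvalues of
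\begin{equation}\label{eqn-P}
Pu=\lambda\rho u .
\end{equation}
When $n=1$, $P$ is the Dirichlet-to-Neumann map of the disk, and the Riemann mapping theorem turns \eqref{eqn-HPS} into $\lambda_k(\rho)\int\rho\leq2\pi k$.

\begin{thm}\label{thm-sphere}
Let $n\geq2$ and $k\geq1$. For every smooth positive function $\rho$ on $S^n$,
\begin{equation}\label{eqn-sphere}
\lambda_k(\rho)\int_{S^n}\rho\leq n!\,|S^n|\,k .
\end{equation}
The constant is sharp for every $n$ and $k$. Equality holds if and only if $k=1$ and $\rho$ is a constant multiple of the Jacobian of a M\"obius transformation.
\end{thm}

The right-hand side of \eqref{eqn-sphere} is again the Weyl term of index $2k$. When $n=2$, $P$ is the Laplacian, and Theorem \ref{thm-sphere} is the inequality $\lambda_k\cdot\mathrm{Area}\leq8\pi k$ of Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP}. Their proof uses the existence theory for maximal metrics and the theory of harmonic two-spheres; ours uses only trial functions. When $n=3$, \eqref{eqn-P} is the fourth order Steklov problem
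$$\Delta^2u=0\ \mbox{ in }B^4,\qquad \p_\nu u=0,\quad -\tfrac12\p_\nu\Delta u-\Delta_{S^3}u=\lambda\rho u\ \mbox{ on }S^3$$
for the boundary operator of Chang and Qing \cite{CQ}, and the sharp bound is $12\pi^2k$. When $n=4$, $P$ is the Paneitz operator, and the sharp bound is $64\pi^2k$. The case $k=1$ follows from Hersch's argument \cite{H} in every dimension; see \cite{PA} for $n=4$. We know of no earlier sharp bound with $n\geq3$ and $k\geq2$.

Hersch \cite{H} used M\"obius transformations to make a sphere-valued map orthogonal to one function. Folding \cite{N,KS} handles two functions, but folded maps are not regular enough for operators of order three or more. The main new tool here is Lemma \ref{lem-balance}, which handles any number $k$ of functions. It replaces the parameter of a M\"obius transformation by a row of $k\times k$ matrices. The resulting maps are known in operator theory as transfer functions, or characteristic functions of row contractions \cite{BTV,Pop}. We show that their energy is at most $k$ times that of a M\"obius transformation.

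Some other ideas are borrowed. The plane waves in Section 3 follow Kr\"oger \cite{Kr}, and the splitting of variables there is in the spirit of Laptev and Weidl \cite{L,LW}. Formula \eqref{eqn-Q} is a form of a known commutator identity; see \cite{Ca}. Sharpness in Theorem \ref{thm-sphere} comes from $k$ concentrating spheres, as in \cite{CE,GP}.

\section{Preliminaries}
In this section we construct the trial maps, prove the balancing lemma, and record some computations on the sphere. Quadratic forms are extended to vector or matrix valued functions by summing over orthonormal components. A star denotes the adjoint.

\subsection{Trial maps}
Let $M$ be $\overline\Omega$ or $S^n$. Fix an integer $k\geq1$, a smooth map $X:M\to S^{N-1}\subset\R^N$, and a smooth map $\xi_0$ from $M$ to a real separable Hilbert space $\cH$. Consider linear maps
$$T=(A_1,\dots,A_N,C):(\R^k)^N\oplus\cH\to\R^k,$$
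where the $A_a$ are $k\times k$ matrices and $C:\cH\to\R^k$. Put
$$A(x)=\sum_ax_aA_a,\qquad D=I-\sum_aA_aA_a^* .$$
The condition $\|T\|\leq1$ is equivalent to $CC^*\leq D$. We write $x\otimes v=(x_1v,\dots,x_Nv)$ for $x\in\R^N$ and $v\in\R^k$. Since $A(x)v=T(x\otimes v,0)$, we have $\|A(x)\|\leq\|T\|$ when $|x|=1$. So, for $\|T\|<1$, we can define smooth maps on $M$ by
\begin{equation}\label{eqn-trial}
\begin{gathered}
\psi_T=(I-A(X))^{-1}C\xi_0,\qquad \xi_T=(X\otimes\psi_T,\xi_0),\\
\Theta_T=(I-T^*T)^{1/2}\xi_T .
\end{gathered}
\end{equation}
The definition of $\psi_T$ says that $T\xi_T=\psi_T$. Hence, for $x,y\in M$,
\begin{equation}\label{eqn-Gram}
\begin{split}
&\langle\Theta_T(x),\Theta_T(y)\rangle=\langle\xi_T(x),\xi_T(y)\rangle-\psi_T(x)\cdot\psi_T(y)\\
&\qquad=\langle\xi_0(x),\xi_0(y)\rangle-\big(1-X(x)\cdot X(y)\big)\,\psi_T(x)\cdot\psi_T(y).
\end{split}
\end{equation}
In the same way $|d\Theta_T|^2=|d\xi_T|^2-|d\psi_T|^2$. Since $|X|=1$ and $X\cdot dX=0$, we obtain
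\begin{equation}\label{eqn-pointwise}
|\Theta_T|^2=|\xi_0|^2,\qquad |d\Theta_T|^2=|d\xi_0|^2+|dX|^2|\psi_T|^2 .
\end{equation}

\begin{lem}\label{lem-balance}
Suppose that $\sup_{\|T\|<1}\|\psi_T\|_{L^2(M)}<\infty$. Then, for any $f_1,\dots,f_k\in L^2(M)$ and any $\epsilon>0$, there is $T$ with $\|T\|<1$ such that
$$\sum_{j=1}^k\Big|\int_Mf_j\Theta_T\Big|^2\leq k\epsilon .$$
\end{lem}

\begin{proof}
For a square integrable map $\Phi$ from $M$ to a Hilbert space $\mathcal F$, define $\mm(\Phi):\mathcal F\to\R^k$ by
$$\mm(\Phi)e=\Big(\int_Mf_j\langle\Phi,e\rangle\Big)_{j=1}^k .$$
Then $\tr\mm(\Phi)\mm(\Phi)^*=\sum_j|\int f_j\Phi|^2$, and $\mm(S\Phi)=\mm(\Phi)S^*$ for any bounded operator $S$.

Given arbitrary $k\times k$ matrices $Z_1,\dots,Z_N$, put
$$Z=(Z_1,\dots,Z_N,\mm(\xi_0)),\qquad T=(\epsilon I+ZZ^*)^{-1/2}Z .$$
Then $\|T\|<1$. The map
$$(Z_1,\dots,Z_N)\mapsto\big(\mm(X_1\psi_T),\dots,\mm(X_N\psi_T)\big)$$
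from $\R^{Nk^2}$ to itself is continuous, and its image is bounded by the hypothesis. By Brouwer's theorem it has a fixed point. At the fixed point, $\mm(\xi_T)=Z$. Writing $G=ZZ^*$, we get
\begin{align*}
\mm(\Theta_T)\mm(\Theta_T)^*&=Z(I-T^*T)Z^*=G-G(\epsilon I+G)^{-1}G\\
&=\epsilon\,G(\epsilon I+G)^{-1}\leq\epsilon I .
\end{align*}
Taking the trace proves the lemma.
\end{proof}

\subsection{The resolvent on a sphere}\label{sec-res}
Let $A_1,\dots,A_{n+1}$ be real $k\times k$ matrices such that $I-A(x)$ is invertible for every $x\in S^n$. Put
$$R=(I-A(x))^{-1},\qquad F=RA(x)=R-I,$$
and let $\omega$ be the matrix valued $1$-form on $S^n$ given by $\omega(e)=RA(e)$. Write $\omega_i=\omega(e_i)$, where $e_1,\dots,e_n$ is an orthonormal basis of $T_xS^n$. We have $\nabla_jR=\omega_jR$, and the Hessian of the position vector is $-\delta_{ij}x$. Therefore
\begin{equation}\label{eqn-omega}
\nabla_j\omega_i=\omega_j\omega_i-\delta_{ij}F,\qquad \dv\omega=\sum_i\omega_i^2-nF .
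\end{equation}

\begin{lem}\label{lem-area}
If $n=2$, then $\int_{S^2}\tr(RDR^*)\leq4\pi k$.
\end{lem}

\begin{proof}
The sum $\sum_aA_aA_a^*$ can be computed in the orthonormal basis $x,e_1,e_2$ of $\R^3$. This gives
$$RDR^*=RR^*-FF^*-\sum_i\omega_i\omega_i^*=I+F+F^*-\sum_i\omega_i\omega_i^* .$$
Since $\tr\omega_i\omega_i^*\geq\tr\omega_i^2$, it follows from \eqref{eqn-omega} that $\tr(RDR^*)\leq k-\dv(\tr\omega)$. Now integrate.
\end{proof}

\subsection{Quadratic forms associated with $P$}
This subsection is used only for Theorem \ref{thm-sphere}. Let $n\geq2$. For smooth functions $u,u'$ and a smooth tangent vector field $v$ on $S^n$, regarded as a map to $\R^{n+1}$, put
\begin{gather*}
\cE(u,u')=\int_{S^n}uPu',\qquad \cE(u)=\cE(u,u),\\
\cQ(u)=\cE(ux)-\cE(u),\qquad \cC(v)=\cE(x\wedge v)-\cE(v).
\end{gather*}
Here $x\wedge v$ has components $x_av_b-x_bv_a$, $a<b$. Let $\cY_l$ be the space of spherical harmonics of degree $l$, and let $r_l=(l+n-2)!/l!$. Norms $\|\cdot\|$ of functions are $L^2$ norms.

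\begin{lem}\label{lem-forms}
Let $u=\sum_lu_l$, with $u_l\in\cY_l$, be a smooth function. Let $v$ be a smooth tangent vector field, and let $v_0$ be its divergence free part, so that $v-v_0$ is a gradient. Then
\begin{gather}
\cQ(u)=n(n-1)\sum_lr_l\|u_l\|^2\geq n!\,\|u\|^2,\label{eqn-Q}\\
\cC(v)=\frac{n-2}{n-1}\cQ(v_0),\label{eqn-C}\\
\cQ(ux+v)-\cQ(u)\geq\cQ(v_0).\label{eqn-gap}
\end{gather}
Equality in \eqref{eqn-gap} holds if and only if $\dv v+(n-2)u=0$.
\end{lem}

\begin{proof}
For a given degree $l$, write $m=l+n-1$. Then
\begin{gather*}
p_{l-1}=l(l-1)r_l,\qquad p_l=lm\,r_l,\qquad p_{l+1}=m(m+1)r_l,\\
r_{l-1}=\frac{l}{m-1}r_l,\qquad r_{l+1}=\frac{m}{l+1}r_l,
\end{gather*}
where the formulas with index $l-1$ are for $l\geq1$. For $h\in\cY_l$, put
$$h^-=hx+\frac{\nabla h}{l}\quad(l\geq1),\qquad h^+=hx-\frac{\nabla h}{m}.$$
Terms containing $h^-$ are omitted below when $l=0$. Extend $h$ as a homogeneous harmonic polynomial, with Euclidean gradient $\p h$. On the sphere $\p h=lh^-$, and the polynomial $hx-|x|^2\p h/(l+m)$ is harmonic. Hence the components of $h^\pm$ lie in $\cY_{l\pm1}$, and
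\begin{equation}\label{eqn-split}
hx=\frac{lh^-+mh^+}{l+m},\qquad \nabla h=\frac{lm}{l+m}(h^--h^+).
\end{equation}
From $\|\nabla h\|^2=lm\|h\|^2$ we get
$$\|h^-\|^2=\frac{l+m}{l}\|h\|^2,\qquad \|h^+\|^2=\frac{l+m}{m}\|h\|^2 .$$
The spaces $\cY_l^\pm=\{h^\pm\ |\ h\in\cY_l\}$ are mutually orthogonal. Let $\cV_l$ be the orthogonal complement of $\cY_{l+1}^-\oplus\cY_{l-1}^+$ in $(\cY_l)^{n+1}$. By \eqref{eqn-split}, the elements of $\cV_l$ are orthogonal to all fields $hx$ and $\nabla h$, so they are tangent and divergence free. The spaces $\cY_l^\pm$ and $\cV_l$ form an orthogonal decomposition of $L^2(S^n,\R^{n+1})$, and each consists of fields whose components have a single degree. The part of $ux+v$ in $\bigoplus_l\cV_l$ is $v_0$.

\emph{Proof of \eqref{eqn-Q}.} By this orthogonality, it suffices to take $u=h\in\cY_l$ with $\|h\|=1$. Then
$$\cQ(h)=r_l\Big(\frac{l^2(l-1)+m^2(m+1)}{l+m}-lm\Big)=r_l(m-l)(m-l+1),$$
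which equals $n(n-1)r_l$. Also $r_l\geq r_0=(n-2)!$.

\emph{Proof of \eqref{eqn-C}.} We use the symmetric bilinear form associated with $\cC$. Let $v'$ be any tangent field. For $h\in\cY_l$ with $l\geq1$, the components of $x\wedge\nabla h$ lie in $\cY_l$. By \eqref{eqn-split}, the tangential part of $P\nabla h$ is
$$\frac{lm}{l+m}\Big(\frac{p_{l-1}}{l}+\frac{p_{l+1}}{m}\Big)\nabla h=p_l\nabla h .$$
Since $\langle x\wedge\nabla h,x\wedge v'\rangle=\nabla h\cdot v'$, it follows that $\cC(\nabla h,v')=0$.

Now extend $w\in\cV_l$ as a homogeneous harmonic polynomial field, and let $dw$ have components $\p_aw_b-\p_bw_a$. The part of $x\wedge w$ of degree $l-1$ is $dw/(l+m)$, and the rest has degree $l+1$. As $p_{l+1}-p_{l-1}=n(l+m)r_l$, we have
$$P(x\wedge w)=p_{l+1}\,x\wedge w-nr_l\,dw .$$
Euler's relation and the derivative of $x\cdot w=0$ give $\langle dw,x\wedge v'\rangle=(l+1)\,w\cdot v'$. Thus
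$$\cC(w,v')=r_l\big(m(m+1)-n(l+1)-lm\big)\int w\cdot v'=n(n-2)r_l\int w\cdot v' .$$
Comparison with \eqref{eqn-Q} proves \eqref{eqn-C}.

\emph{Proof of \eqref{eqn-gap}.} Write $ux+v=v_0+\sum_l(h_l^-+g_l^+)$, with $h_l,g_l\in\cY_l$ and $h_0=0$. Then $u_l=h_l+g_l$. By \eqref{eqn-Q}, the summands are orthogonal for $\cQ$. For $l\geq1$,
$$\cQ(h_l^-)+\cQ(g_l^+)=(l+m)\Big(\frac{\cQ(h_l)}{m-1}+\frac{\cQ(g_l)}{l+1}\Big)\geq\cQ(h_l+g_l)$$
by the Cauchy-Schwarz inequality, because $(m-1)+(l+1)=l+m$. For $l=0$ we have $\cQ(g_0^+)=(n-1)\cQ(g_0)\geq\cQ(g_0)$. Summing gives \eqref{eqn-gap}. In both cases, equality means $(m-1)g_l-(l+1)h_l=0$. The part of $\dv v$ of degree $l$ is $lg_l-mh_l$, so this expression is the part of $\dv v+(n-2)u$ of degree $l$.
\end{proof}

\section{Proof of Theorem \ref{thm-domain}}
We use the maps of Section 2 in two of the variables, and plane waves in the others.

\begin{proof}
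For $(V,b)=(0,\sigma_k)$ and for $(V,b)=(\mu_k,0)$, the form $\q$ is nonnegative on a subspace of codimension $k$. So \eqref{eqn-domain} follows from \eqref{eqn-potential}. To prove \eqref{eqn-potential}, put
$$\Lambda=\frac1{|\Omega|}\Big(\int_\Omega V+\int_{\p\Omega}b\Big).$$
We may assume that $\Lambda>0$. The operator defined by $\q$ is bounded below and has discrete spectrum. Multiply each of its orthonormal eigenfunctions with eigenvalue $-\kappa<0$ by $\sqrt\kappa$, and add zero functions if necessary. This gives $f_1,\dots,f_k\in L^2(\Omega)$ such that
\begin{equation}\label{eqn-lower}
\q(u)\geq-\sum_{j=1}^k\Big(\int_\Omega f_ju\Big)^2\qquad\mbox{for all }u\in H^1(\Omega).
\end{equation}

Write the points of $\R^n$ as $(y,z)\in\R^2\times\R^{n-2}$. Let $X=X(y)\in S^2$ be the inverse stereographic projection. Then $|dX|^2dy$ is twice the pull-back of the area form of $S^2$. Let $B$ be the ball $\{|\eta|^2<\Lambda\}$ in $\R^{n-2}$, let $\cH=L^2(B)$, and define $\xi_0=\xi_0(z)\in\cH$ by
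$$\xi_0(z)(\eta)=(2\pi)^{-(n-2)/2}\big(\cos(\eta\cdot z)+\sin(\eta\cdot z)\big).$$
When $n=2$, we regard $\R^0$ as a point of measure one, so that $\cH=\R$ and $\xi_0=1$. Since $B$ is symmetric about the origin,
\begin{equation}\label{eqn-waves}
|\xi_0|^2=(2\pi)^{2-n}\int_Bd\eta,\qquad |d\xi_0|^2=(2\pi)^{2-n}\int_B|\eta|^2d\eta .
\end{equation}
By Plancherel's theorem, $\int_{\R^{n-2}}\langle h,\xi_0(z)\rangle^2dz=\|h\|^2$ for $h\in\cH$.

Let $\|T\|<1$ and $R=(I-A(X(y)))^{-1}$. Applying the last identity to the rows of $RC$, we get
$$\int_{\R^{n-2}}|\psi_T(y,z)|^2dz=\tr(RCC^*R^*)\leq\tr(RDR^*).$$
So, by Lemma \ref{lem-area},
\begin{equation}\label{eqn-8pi}
\int_\Omega|dX|^2|\psi_T|^2\leq\int_{\R^n}|dX|^2|\psi_T|^2\leq2\int_{S^2}\tr(RDR^*)\leq8\pi k .
\end{equation}
As $|dX|$ has a positive lower bound on $\Omega$, Lemma \ref{lem-balance} applies. Take $T$ as in that lemma, and sum \eqref{eqn-lower} over the components of $\Theta_T$. By \eqref{eqn-pointwise}, \eqref{eqn-waves} and \eqref{eqn-8pi},
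$$-k\epsilon\leq\q(\Theta_T)\leq8\pi k-(2\pi)^{2-n}|\Omega|\int_B(\Lambda-|\eta|^2)\,d\eta .$$
Slicing the ball of radius $\sqrt\Lambda$ in $\R^n$ into disks shows that
$$\pi\int_B(\Lambda-|\eta|^2)\,d\eta=|B^n|\Lambda^{n/2}.$$
Letting $\epsilon\to0$, we obtain $(2\pi)^{-n}|B^n||\Omega|\Lambda^{n/2}\leq2k$. That is, $\Lambda\leq W(2k)$.
\end{proof}

\section{Proof of Theorem \ref{thm-sphere}}
Throughout this section $n\geq2$ and $c_n=n!\,|S^n|=\cE(x)$. We first extend Lemma \ref{lem-area} to all dimensions.

\begin{prop}\label{prop-energy}
Let $A_1,\dots,A_{n+1}$ be real $k\times k$ matrices and let $C\in\R^k$ be a column vector with $CC^*\leq D$. Suppose that $I-A(x)$ is invertible for every $x\in S^n$. Then $\psi=(I-A(x))^{-1}C$ satisfies
$$\cQ(\psi)\leq c_nk .$$
If equality holds, then $k=1$ and $CC^*=D>0$.
\end{prop}

\begin{proof}
We use the notation of Section \ref{sec-res}. For a constant matrix $S$ with $k$ rows, $\cQ(RS)=\tr(\Gamma SS^*)$, where $\Gamma$ is the Gram matrix of the columns of $R$ with respect to $\cQ$. By \eqref{eqn-Q}, $\Gamma$ is positive definite. Hence
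\begin{equation}\label{eqn-I}
\cQ(\psi)\leq\tr(\Gamma D)=\cQ(R)-\sum_a\cQ(RA_a),
\end{equation}
with equality only if $CC^*=D$.

\emph{Step 1: a scalar identity.} Let $t$ be a constant, $f$ a function and $v$ a tangent vector field on $S^n$. Put $u=t+f$ and $U=fx+v$. For $x,y\in S^n$, let $s=1-x\cdot y$ and
$$g(x,y)=u(x)-U(x)\cdot y=t+sf(x)-v(x)\cdot y .$$
In the following expression, all terms containing $f$ cancel:
\begin{align*}
&g(x,y)g(y,x)-s\big(u(x)u(y)-U(x)\cdot U(y)\big)\\
&\quad=t^2\,x\cdot y-t\big(v(x)\cdot y+v(y)\cdot x\big)\\
&\quad\qquad+(v(x)\cdot y)(v(y)\cdot x)+s\,v(x)\cdot v(y)\\
&\quad=(tx-v(x))\cdot(ty-v(y))-\langle x\wedge v(x),y\wedge v(y)\rangle .
\end{align*}
For a smooth function $K$ on $S^n\times S^n$, let $\tau(K)$ be the integral over the diagonal of $P_yK(x,y)$. For functions $h,h'$ we then have
$$\tau\big(h(x)h'(y)\big)=\cE(h,h'),\qquad \tau\big(s\,h(x)h(y)\big)=-\cQ(h),\qquad\tau(1)=0 .$$
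Also $\cE(x,v)=n!\int x\cdot v=0$. Applying $\tau$ to the identity above gives
\begin{equation}\label{eqn-scalar}
\tau\big(g(x,y)g(y,x)\big)+\cQ(u)-\cQ(U)=c_nt^2-\cC(v).
\end{equation}

\emph{Step 2: the inequality.} Choose a basis $\{E_\alpha\}$ of the $k\times k$ matrices that is orthonormal for the Hilbert-Schmidt product and consists of symmetric and skew-symmetric matrices. We denote sums over the two kinds by $\sum_+$ and $\sum_-$. Identifying $1$-forms with tangent fields, write
$$I=\sum_\alpha t^\alpha E_\alpha,\qquad F=\sum_\alpha f^\alpha E_\alpha,\qquad\omega=\sum_\alpha v^\alpha E_\alpha .$$
Then $\sum_+(t^\alpha)^2=k$, and $t^\alpha=0$ when $E_\alpha$ is skew-symmetric. Define $u^\alpha,U^\alpha,g^\alpha$ from $t^\alpha,f^\alpha,v^\alpha$ as in Step 1. The $u^\alpha$ are the components of $R$. The $U^\alpha$ are the components of $(RA_1,\dots,RA_{n+1})$, whose normal and tangential parts are $Fx$ and $\omega$. So the $g^\alpha(x,y)$ are the components of
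$$G(x,y)=(I-A(x))^{-1}(I-A(y)).$$
Put
$$a_\alpha=\cQ(u^\alpha)-\cQ(U^\alpha),\qquad b_\alpha=\tau\big(g^\alpha(x,y)g^\alpha(y,x)\big).$$
The key point is that $G(x,y)G(y,x)=I$. Taking the trace and applying $\tau$, we get $\sum_+b_\alpha-\sum_-b_\alpha=0$. Therefore, by \eqref{eqn-I} and \eqref{eqn-scalar},
\begin{equation}\label{eqn-sum}
\begin{split}
\tr(\Gamma D)=\sum_\alpha a_\alpha&=\sum\nolimits_+(a_\alpha+b_\alpha)+\sum\nolimits_-\big(2a_\alpha-(a_\alpha+b_\alpha)\big)\\
&=c_nk-\sum\nolimits_+\cC(v^\alpha)+\sum\nolimits_-\big(2a_\alpha+\cC(v^\alpha)\big).
\end{split}
\end{equation}
By Lemma \ref{lem-forms}, $\cC\geq0$. When $E_\alpha$ is skew-symmetric we have $u^\alpha=f^\alpha$, and the same lemma gives
\begin{equation}\label{eqn-skew}
-a_\alpha\geq\cQ(v_0^\alpha)\geq\cC(v^\alpha).
\end{equation}
So $2a_\alpha+\cC(v^\alpha)\leq a_\alpha\leq0$ for these $\alpha$. This proves $\cQ(\psi)\leq c_nk$.

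\emph{Step 3: equality.} Suppose that $\cQ(\psi)=c_nk$. Then $CC^*=D$, so it suffices to show that $D$ is invertible. By \eqref{eqn-sum}, \eqref{eqn-skew} and Lemma \ref{lem-forms}, we have $(n-2)v_0^\alpha=0$ for symmetric $E_\alpha$, and
\begin{equation}\label{eqn-equal}
v_0^\alpha=0,\qquad\dv v^\alpha+(n-2)f^\alpha=0
\end{equation}
for skew-symmetric $E_\alpha$.

We claim that the $\omega_i$ commute. If $n\geq3$, all the $v^\alpha$ are gradients, so $\nabla_j\omega_i=\nabla_i\omega_j$, and the claim follows from \eqref{eqn-omega}. If $n=2$, then \eqref{eqn-equal} forces $v^\alpha=0$ for skew-symmetric $E_\alpha$. So $\omega_1$, $\omega_2$ and $\nabla_1\omega_2=\omega_1\omega_2$ are symmetric, and the claim follows again.

Differentiate $[\omega_i,\omega_j]=0$ in the direction $e_i$, with $i\neq j$. By \eqref{eqn-omega}, this gives $[F,\omega_j]=0$. Each $A_a$ is $R^{-1}$ times a linear combination of $F$ and the $\omega_j$. Hence the $A_a$ commute.

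Let $D'=I-\sum_aA_a^2$. Suppose that $D'$ is singular. Then the complex kernel of $D'^*$ contains a common eigenvector $w$ of the $A_a^*$, say $A_a^*w=\zeta_aw$. We have $\sum\zeta_a^2=1$, and $D\geq0$ gives $\sum|\zeta_a|^2\leq1$. So $\zeta$ is real, $\zeta\in S^n$, and $A(\zeta)^*w=w$. This contradicts the hypothesis. Thus $D'$ is invertible.

By \eqref{eqn-equal}, \eqref{eqn-omega} and commutativity, the matrix
$$\dv\omega+(n-2)F=\sum_i\omega_i^2-2F=R^2\sum_aA_a^2-F^2-2F=I-R^2D'$$
is symmetric. Hence $(I-A(x))^2D'^{-1}$ is symmetric for every $x\in S^n$. Its mean over $S^n$ is $\frac{n+2}{n+1}D'^{-1}-\frac1{n+1}I$, and its odd part is $-2A(x)D'^{-1}$. So $D'$ and $A_aD'^{-1}$ are symmetric. They commute, so $A_a$ is symmetric. Therefore $D=D'$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sphere}]
\emph{The inequality.} In \eqref{eqn-trial}, take $M=S^n$, $X(x)=x$, $\cH=\R$ and $\xi_0=1$. By Proposition \ref{prop-energy} and \eqref{eqn-Q}, $\|\psi_T\|^2\leq k|S^n|$ whenever $\|T\|<1$. Let $\varphi_0,\dots,\varphi_{k-1}$ be the first $k$ eigenfunctions of \eqref{eqn-P}, and apply Lemma \ref{lem-balance} with $f_j=\rho\varphi_{j-1}$. Along a sequence $\epsilon\to0$, the operators given by the lemma converge to some $T$ with $\|T\|\leq1$, and the corresponding maps converge weakly in $L^2$ to some $\psi$. In the limit,
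\begin{equation}\label{eqn-limit}
\psi=T(x\otimes\psi,1),
\end{equation}
and $\Theta=(I-T^*T)^{1/2}(x\otimes\psi,1)$ satisfies $\int\rho\varphi_j\Theta=0$ for $0\leq j\leq k-1$. By \eqref{eqn-limit}, formula \eqref{eqn-Gram} holds almost everywhere for $\Theta$ and $\psi$, and $|\Theta|=1$. In particular $\Theta$ is not constant, so $\psi\neq0$.

Let $L\subset\R^k$ be the smallest subspace containing $\psi(x)$ for almost every $x$, and let $k'=\dim L$. Restrict $T$ to $L^{n+1}\oplus\R$ and compose it with the orthogonal projection onto $L$. This gives $T'=(A_1',\dots,A_{n+1}',C')$ with $\|T'\|\leq1$, for which \eqref{eqn-limit} still holds.

We claim that $I-A'(y)$ is invertible for every $y\in S^n$. Otherwise $A'(y)w=w$ for a unit vector $w\in L$. The vector $T'^*w$ has norm at most $1$, and its inner product with the unit vector $(y\otimes w,0)$ is $1$. So $T'^*w=(y\otimes w,0)$, and \eqref{eqn-limit} gives $(1-x\cdot y)\,\psi(x)\cdot w=0$ almost everywhere. This contradicts the minimality of $L$.

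Thus $\psi=(I-A'(x))^{-1}C'$, and $\psi$ and $\Theta$ are smooth. Applying $\tau$ to \eqref{eqn-Gram} gives $\cE(\Theta)=\cQ(\psi)$. By the variational principle for each component of $\Theta$, and by Proposition \ref{prop-energy},
\begin{equation}\label{eqn-final}
\lambda_k(\rho)\int\rho=\lambda_k(\rho)\int\rho|\Theta|^2\leq\cE(\Theta)=\cQ(\psi)\leq c_nk'\leq c_nk .
\end{equation}

\emph{Equality.} For a M\"obius transformation $\phi$ of $S^n$ with Jacobian $J_\phi$, the conformal covariance of $P$ \cite{Be,Br} reads
\begin{equation}\label{eqn-cov}
P(u\circ\phi)=J_\phi\,(Pu)\circ\phi .
\end{equation}
Hence $\lambda_1(J_\phi)=p_1=n!$, and equality holds in \eqref{eqn-sphere} when $k=1$ and $\rho$ is a multiple of $J_\phi$.

Conversely, suppose that equality holds throughout \eqref{eqn-final}. By Proposition \ref{prop-energy}, $k=k'=1$ and
$$\psi=\pm\frac{\sqrt{1-|a|^2}}{1-a\cdot x}\qquad\mbox{for some }a\in\R^{n+1},\ |a|<1 .$$
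Up to sign, this is the conformal factor of a M\"obius transformation $\phi$, so $1-\phi(x)\cdot\phi(y)=(1-x\cdot y)\psi(x)\psi(y)$. By \eqref{eqn-Gram}, $\Theta$ is $\phi$ followed by a linear isometry. Equality in the variational principle gives $P\phi=\lambda_1(\rho)\rho\,\phi$, while \eqref{eqn-cov} gives $P\phi=n!J_\phi\,\phi$. So $\rho$ is a multiple of $J_\phi$.

\emph{Sharpness.} Let $\phi_t$ be the M\"obius transformation which is the dilation by $e^t$ in stereographic coordinates. Put
$$\rho_t=\sum_{j=1}^kJ_{\phi_{jt}},\qquad\mbox{so that}\qquad\int\rho_t=k|S^n| .$$
Let $\dot H$ be the Hilbert space $H^{n/2}(S^n)/\R$ with inner product $\cE$. Subtracting the mean value defines a compact operator $S:\dot H\to L^2(S^n)$ with $\|S\|^2=1/n!$. By \eqref{eqn-cov}, $U_tu=u\circ\phi_{-t}$ defines a group of isometries of $\dot H$. As $t\to+\infty$ or $t\to-\infty$, the map $\phi_{-t}$ converges almost everywhere to a constant. For smooth $u$ and $u'$, it follows from $\int Pu'=0$ that
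$$\cE(U_tu,u')=\int(u\circ\phi_{-t})Pu'\to0 .$$
So $U_t\to0$ weakly, and by compactness $\|SU_tS^*\|\to0$.

Define $B_t:\dot H\to L^2(S^n)^k$ by $B_tu=(SU_{jt}u)_{j=1}^k$. The blocks of $B_tB_t^*$ are $SU_{(i-j)t}S^*$. Hence $\|B_t\|^2\to1/n!$ as $t\to\infty$. If $u$ satisfies the $k$ linear conditions $\int uJ_{\phi_{jt}}=0$, $1\leq j\leq k$, then a change of variables gives
$$\int\rho_tu^2=\|B_tu\|^2\leq\|B_t\|^2\,\cE(u).$$
By the max-min principle, $\lambda_k(\rho_t)\geq\|B_t\|^{-2}$. Therefore $\lambda_k(\rho_t)\int\rho_t\to c_nk$ as $t\to\infty$.
\end{proof}

\end{document}
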